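\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vt}{\vartheta}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Var}{Var}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title[Stationary Measures of Kawasaki Dynamics]{Stationary Measures and Relaxation of
Kawasaki Dynamics in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
At high temperature and in every dimension, each stationary measure of the Kawasaki
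dynamics is a mixture of Gibbs measures, and the process approaches the set of such
mixtures at a power rate from any initial configuration. We deduce this from a H\"older
estimate of Nash type for the local fugacity.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

Our subject is the large time behavior of the Kawasaki dynamics, the Markov process on
$\{0,1\}^{\bbZ^d}$ with generator
\begin{equation}\label{gen}
L=\sum_b L_b,\qquad L_bf(\eta)=c_b(\eta)\,[f(\eta^b)-f(\eta)].
\end{equation}
Here $b$ runs over the nearest neighbor bonds, and $\eta^b$ is $\eta$ with the values at
the two ends of $b$ exchanged. Let $H$ be a translation invariant Hamiltonian of range $r$.
Thus the energy $-\log v_x(\eta)$ needed to add a particle at $x$ depends only on the
$\eta_y$ with $0<|y-x|\le r$, where $|\cdot|$ is the sup norm. Let $J_y$ be the largest change
in $\log v_0$ caused by flipping $\eta_y$. The rate $c_b$ is to depend only on the set
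$A_b$ of sites within distance $r$ of $b$, and our hypotheses are
\begin{alignat}{2}
&\text{(i)}\quad&& 0<c_-\le c_b\le c_+,\qquad
c_b(\eta^b)=c_b(\eta)\,e^{H(\eta^b)-H(\eta)},\label{db}\\
&\text{(ii)}\quad&& \sum_{y\ne0}\tanh(J_y/4)<1.\label{dob}
\end{alignat}

Condition \eqref{dob} is Dobrushin's, in a form that holds for all chemical potentials at
once. For the nearest neighbor Ising model it reads $2d\tanh|\beta|<1$. It gives one Gibbs
measure for each chemical potential in $[-\infty,\infty]$. Let $\cM$ be the set of mixtures
of these. By \eqref{db}, they are all stationary. We prove the converse.

\begin{theorem}\label{T1}
Assume \eqref{db} and \eqref{dob}, and let $d\ge1$. Every stationary measure of \eqref{gen}
belongs to $\cM$. More generally, for any initial law, every weak limit point of the law of
$\eta_t$ as $t\to\infty$ belongs to $\cM$.
\end{theorem}

\noindent{\it Remark.} Neither the measures nor the rates are assumed translation invariant.
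No gradient condition or monotonicity is used.

\smallskip
Whether stationary measures must be equilibrium measures is an old question. For
translation invariant rates and measures, the free energy method answers it; see Georgii
\cite{Ge1}. Holley and Stroock \cite{HS} removed translation invariance for spin flip
dynamics in dimensions one and two, and their method carries over to exchange dynamics
\cite{Ge1,Va}. It bounds the entropy production in a cube of radius $R$ by $CR^{d-2}$ (see
also \cite{Fr}), and this settles nothing when $d\ge3$. If the rates do not depend on
$\eta$, duality reduces the question to one about harmonic functions
\cite[Chapter~VIII]{Li}. For general rates in $d\ge3$ the problem has, as far as we know,
been open even for $H=0$. Some structure is needed, since exclusion processes with a drift
have many other stationary measures \cite{BL}.

The quantitative theory of \eqref{gen} does not decide the matter. The spectral gap
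of \cite{LY} concerns a closed box. The hydrodynamic limits of \cite{VY,FGW} describe spatial
averages, which cannot detect a disturbance near one site. The relaxation estimates of
\cite{CCR,GY} are in $L^2$ of a single equilibrium measure.

One difficulty is that the law of $\eta_t$ need not converge. Take $H=0$ and $c_b=1$, and
fill the shells $e^{n^2}<|x|\le e^{(n+1)^2}$ for even $n$ only. Then $\bbP(\eta_t(0)=1)$ comes
arbitrarily close to both $0$ and $1$ at late times. Kirsch and Simon \cite{KS} met the same
obstacle, and gave this kind of example, for the forced Burgers equation. They observed that
the quotient of a solution by the ground state need not converge: it is enough that its
gradient decays. That decay follows from the H\"older theory of divergence form equations,
which asks for no averaging property of the data or the coefficients.

We apply their idea to the density of the law of $\eta_t$ with respect to a Gibbs measure.
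The gradients are now the exchanges. This density solves an equation in
infinitely many variables, so Nash's theorem does not apply to it directly. Instead we measure
the oscillation $X(R)$ of the local fugacity in a space-time cylinder of radius $R$, and prove
two estimates. With overwhelming probability,
\begin{equation}\label{i1}
X(\delta R)\le\tfrac12\,\sigma(R),\qquad \sigma(R)=\max\bigl(X(R),R^{1/8-d/2}\bigr),
\end{equation}
for a fixed $\delta>0$. Moreover, given the fugacity profile,
\begin{equation}\label{i2}
\text{the Dirichlet form, summed over a smaller cylinder, is at most }C\sigma(R)^2R^d.
\end{equation}
Iterating \eqref{i1} brings $X$ almost down to the level $R^{-d/2}$ of equilibrium
fluctuations. Then \eqref{i2} leaves a total of $R^{1/4}$ for a time interval of length $R^2$,
whatever the dimension. This gives a quantitative form of Theorem~\ref{T1}.

\begin{theorem}\label{T2}
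Assume \eqref{db} and \eqref{dob}. There are $\alpha>0$ and $C$, depending only on
$d,H,r,c_\pm$, with the following property. For every initial law, every $x\in\bbZ^d$ and every
$T\ge1$, there is $\nu\in\cM$ such that the law of $\eta_T$ and $\nu$, restricted to
$\{y:|y-x|\le T^\alpha\}$, differ by at most $CT^{-\alpha}$ in total variation.
\end{theorem}

\noindent{\it Remarks.} 1. Since $\cM$ is weakly compact, Theorem~\ref{T1} follows.

\smallskip
2. We do not find the best $\alpha$, we do not show that $\nu$ can be taken extremal for a
deterministic initial state, and we say nothing about low temperatures.

\smallskip
3. Several tools are borrowed. The iteration by compactness is in the style of Avellaneda and
Lin \cite{AL}. Nested entropies come from \cite{HS} and local Gibbs reference measures from
Yau \cite{Ya}. Caccioppoli inequalities in $L^2$ for particle systems appear in
\cite{GGM,FGW}. Conditioning on a few observables to remove correlations is familiar from
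mean field theory; see \cite{Au}.

\medskip
Section~\ref{s2} states \eqref{i1} and \eqref{i2} precisely and derives Theorem~\ref{T2} from
them. Sections~\ref{s3} and \ref{s4} show that a small Dirichlet form forces local equilibrium.
Section~\ref{s5} proves \eqref{i2}, and Section~\ref{s6} proves \eqref{i1}.

\section{Reduction to Estimates on the Fugacity Profile}\label{s2}

We take $x=0$ and work on a torus whose side is as large as we please compared with $T$.
We keep the given rates on a large cube and use Metropolis rates elsewhere. No constant will depend
on the side, so we may let it tend to infinity at the end. By convexity the initial state may be
taken deterministic. We start at time $-T$ and study time $0$. The constants in $\lesssim$ and
$\asymp$ depend only on $d,H,r,c_\pm$, and $R$ is always large.

For a field $\lambda=(\lambda_x)$, let $\nu_\lambda$ be proportional to
$\exp(-H+\sum\lambda_x\eta_x)$, and let $\nu^\tau_{\lambda,U}$ be its conditional law in $U$ given
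$\tau$ outside. By \eqref{dob}, the Dobrushin matrix has row sums bounded by a constant less than
one, for all $\lambda$. Dobrushin's comparison theorem \cite[Chapter~8]{Ge2} and Wu's Poincar\'e
inequality \cite{Wu} then give, for $A\subset U$,
\begin{gather}
\bigl\|\nu^\tau_{\lambda,U}|_A-\nu^{\tau'}_{\lambda,U}|_A\bigr\|_{TV}
\lesssim|A|\,e^{-c\dist(A,\{\tau\ne\tau'\})},\label{mix}\\
\Var_\nu f\lesssim\sum_{x\in U}\nu(\Var_xf),\qquad\nu=\nu^\tau_{\lambda,U},\label{poi}
\end{gather}
where $\Var_x$ is the variance given all spins but $\eta_x$. We use \eqref{dob} only through these
two bounds. The derivative of $\log\nu_\lambda(\eta_A|\eta_\Lambda)$ in $\lambda_y$ is
$\nu_\lambda(\eta_y|\eta_{\Lambda\cup A})-\nu_\lambda(\eta_y|\eta_\Lambda)$, so \eqref{mix} implies
\begin{equation}\label{field}
\bigl|\log\nu_\lambda(\eta_A|\eta_\Lambda)-\log\nu_{\lambda'}(\eta_A|\eta_\Lambda)\bigr|
\lesssim\sum_ye^{-c\dist(y,A)}|\lambda_y-\lambda'_y|.
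\end{equation}

To treat all densities uniformly, we write a constant field as $\lambda(\vt)=2\log\tan\vt$ with
$0\le\vt\le\pi/2$. Let $\nu_\vt$ be the corresponding measure and $\rho(\vt)$ its density. Under
$\nu_\vt$, given any other spins, a site is occupied with probability $\asymp\sin^2\vt$ and
empty with probability $\asymp\cos^2\vt$. The variance of the particle number per site is
$\asymp\sin^22\vt$: the upper bound is \eqref{poi}, and the lower bound comes from conditioning
on the complement of a sparse sublattice. Since $\lambda'(\vt)=4/\sin2\vt$, we get
$\rho'(\vt)\asymp\sin2\vt$. Hence $\Delta=|\rho(\vt')-\rho(\vt)|$ obeys
\begin{equation}\label{angle}
\Delta\asymp|\vt'-\vt|\,(\sin2\vt+|\vt'-\vt|),\qquad
(\vt'-\vt)^2\asymp\frac{\Delta^2}{\Delta+\sin^22\vt}.
\end{equation}
Applying \eqref{poi} to tilted fields, we also have, when all $|t_x|\le1$,
\begin{equation}\label{lap}
\log\nu_\vt\Bigl(\exp\sum t_x(\eta_x-\rho(\vt))\Bigr)\lesssim\sin^22\vt\sum t_x^2.
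\end{equation}

Write $\mu_W$ for the marginal of $\mu$ on $W$, and $S_W(\mu|\nu)$ for the relative entropy of
$\mu_W$ with respect to $\nu_W$. Let $h(\mu,\nu)=\|\sqrt\mu-\sqrt\nu\|_{\ell^2}$ be the Hellinger
distance. If $W$ contains the $r$-neighborhoods of $x$ and $y$, put
\[
D^W_{xy}(\mu)=\sum_{\eta\in\{0,1\}^W}\Bigl(\sqrt{\mu_W(\eta)}
-\sqrt{\mu_W(\eta^{xy})\,e^{H(\eta^{xy})-H(\eta)}}\Bigr)^2,
\]
and let $D(W;\mu)=\sum_{b:A_b\subset W}D_b^W(\mu)$. The form $D^W_{xy}$ is bounded, convex in $\mu$
and increasing in $W$.

Next we define the profile. For an integer $\ell$ and $B\in\bbZ^d$, let
\[
K_B(y)=(1-|y/\ell-B|)_+^{d+2},\quad N_B=\sum_yK_B(y)\eta_y,\quad
\Theta_B=\rho^{-1}(N_B/|K|),
\]
where $|K|=\sum_yK_B(y)\asymp\ell^d$. Let $B(x)=\lfloor x/\ell\rfloor$. Fix
\[
\kappa=\frac1{8(d+2)},\qquad p=2+\frac\kappa d .
\]
At scale $R$, with $2R^2\le T$, we take $\ell=\lceil R^{1-\kappa}\rceil$ and write
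\[
\Lambda(a)=\{|x|\le aR\},\qquad Q(a)=\Lambda(a)\times(-a^2R^2,a^2R^2).
\]
The \emph{profile} is the random function on $Q(1)$ given by
\begin{equation}\label{prof}
\vt_R(x,t)=\rho^{-1}\Bigl(\frac{\lfloor N_{B(x)}(\eta_{t'})\rfloor+1}{|K|+2}\Bigr),
\qquad t'=\ell^2\lfloor t/\ell^2\rfloor.
\end{equation}
It obeys $\sin2\vt_R\gtrsim\ell^{-d/2}$. Since $(R/\ell)^{d+2}\le R^{1/8}$, there are at most
$\exp(CR^{1/8}\log R)$ possible profiles. Let $X(R)$ be the distance from $\vt_R$ to the constants
in $L^p$ of the uniform probability measure on $Q(1)$, and define $\sigma=\sigma(R)$ by \eqref{i1}.
Then
\begin{equation}\label{sig}
\sigma\le1,\qquad\sigma^2R^d\ge R^{1/4},\qquad\sigma^{2-p}\le R^{\kappa/2}.
\end{equation}
Let $\vt_*$ be the point of $[\sigma/2,\pi/2-\sigma/2]$ nearest to the best constant, and let
$s=\sin2\vt_*$. Then $s\ge\sigma/2$, and $\vt_R$ is within $2\sigma$ of $\vt_*$ in $L^p$.

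Call an event $E$ \emph{admissible} at scale $R$ if it has the form
$\{\eta_{t_1}\in E_1,\dots,\eta_{t_n}\in E_n\}$, if $\bbP(E)\ge\exp(-R^{1/6})$, and if $\vt_R$ is
the same function throughout $E$. Let $\mu^E_t$ be the law of $\eta_t$ given $E$. The rest of the
paper proves three propositions.

\begin{proposition}\label{PA}
If $E$ is admissible, then
\[
\int_{|t|<(7R/8)^2}D(\Lambda(\tfrac78);\mu^E_t)\,dt
+\sup_{|t|<(2R/3)^2}S_{\Lambda(2/3)}(\mu_t^E|\nu_{\vt_*})\lesssim\sigma^2R^d.
\]
\end{proposition}

\begin{proposition}\label{PB}
There is $\delta\in(0,\frac14)$ such that the following holds for large $R$. If $E$ is admissible at
scale $R$ and also determines $\vt_{\delta R}$, then $X(\delta R)\le\sigma(R)/2$ on $E$.
\end{proposition}

\begin{proposition}\label{PC}
Let $\ell$ be large and $V=\{|x|\le10\ell\}$. If $D^V_b(\mu)\lesssim\ell^{-4}$ whenever
$A_b\subset V$, then on $\{|x|\le\ell^{1/(2d)}\}$ the measure $\mu$ is within $C\ell^{-1/4}$ of a
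mixture of the $\nu_\vt$ in total variation.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T2}]
By counting, outside a set of probability $\exp(-R^{1/8})$ the observed value of
$(\vt_R,\vt_{\delta R})$ defines an admissible event. Apply Proposition~\ref{PB} at the scales
$R_i=\delta^i\sqrt{T/2}$. Outside a set of probability $C\exp(-R_i^{1/8})$,
\[
X(R_i)\le\max(2^{-i},R_i^{1/8-d/2}).
\]
Let $R=R_i$ for the first $i$ at which the second entry is the larger. Then $R$ is at least a
fixed positive power of $T$. Up to a part of mass $C\exp(-R^{1/8})$, the law $\mu_t$ of
$\eta_t$ is a mixture of laws $\mu^E_t$ to which Proposition~\ref{PA} applies with
$\sigma^2R^d=R^{1/4}$.

Let $A_b\subset\Lambda(\frac14)$, let $|f|\le1$ depend only on $\Lambda(\frac14)$, and put $g=L_bf$
and $G(t)=\mu_t(g)$. By \eqref{db} and Cauchy--Schwarz,
$G(t)^2\lesssim D_b^{\Lambda(1/4)}(\mu_t)$. Convexity therefore gives
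\begin{equation}\label{G2}
\int_0^RG(t)^2\,dt\lesssim R^{1/4}.
\end{equation}

To pass to a single time we use a Cauchy estimate in complex time, as \cite{KS} do following
Davies. A symmetric Markov semigroup is analytic and contractive on $L^q$, $q\ge2$, in the sector
$|\arg u|<\pi/q$ \cite[Chapter~III]{St}. So $F=Le^{uL}g$ obeys
$\|F\|_{L^q(\nu_\vt)}\lesssim q/u$, and hence $\nu_\vt(e^{cu|F|})\lesssim1$ for every $\vt$. Take
$u=R^{3/4}$. We have $|F|\lesssim R^d$. By finite speed of propagation \cite[Section~I.4]{Li},
$F$ is within $Ce^{-cR}$ of a function of the spins in $\Lambda(\frac23)$. The entropy inequality
and Proposition~\ref{PA} now show that, for $0\le t\le R$,
\[
|G'(t)|=|\mu_{t-u}(F)|\lesssim R^{1/4}/u=R^{-1/2}.
\]
Together with \eqref{G2}, this yields $|G(0)|^3R^{1/2}\lesssim R^{1/4}$. Take the supremum over $f$
and use $(\sqrt m-\sqrt{m'})^2\le|m-m'|$. The result is
$D_b^{\Lambda(1/4)}(\mu_0)\lesssim R^{-1/12}$. Proposition~\ref{PC} with
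$\ell=\lceil R^{1/48}\rceil$ finishes the proof.
\end{proof}

\section{Static Estimates on the Local Fugacity}\label{s3}

In this section $\mu$ is any probability measure on $\{0,1\}^V$. We write $\xi+x$ for $\xi$ with a
particle added at $x$. If $|x-y|>r$, then
\begin{equation}\label{far}
D^V_{xy}\asymp\sum_{\xi:\,\xi_x=\xi_y=0}
\Bigl(\sqrt{v_y(\xi)\mu(\xi+x)}-\sqrt{v_x(\xi)\mu(\xi+y)}\Bigr)^2.
\end{equation}
Bounds like the next one are known as moving particle lemmas \cite{SY,VY}. We include a proof,
based on the argument for site disorder in Quastel \cite{Qu}.

\begin{lemma}\label{move}
If $V$ contains the $r$-neighborhood of a shortest lattice path $\Gamma$ from $x$ to $y$, then
$D_{xy}^V\lesssim|x-y|\sum_{b\in\Gamma}D^V_b$.
\end{lemma}

\begin{proof}
If $|x-y|$ is bounded, write the exchange as a product of boundedly many exchanges along $\Gamma$ and
telescope. Otherwise, choose $x=x_0,\dots,x_n=y$ on $\Gamma$, with bounded gaps and mutual distances
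greater than $r$, and fix all the other spins. The numbers $\pi_i=v_{x_i}$ are then constants. For
$\xi\subset\{0,\dots,n\}$ let $\pi^\xi=\prod_{i\in\xi}\pi_i$ and $f(\xi)=\sqrt{\mu(\xi)/\pi^\xi}$. By
\eqref{far}, the contribution to $D^V_{x_ix_k}$ is comparable to
\[
E_{ik}=\sum_{\xi\not\ni i,k}\pi^\xi\,[f(\xi+i)-f(\xi+k)]^2 .
\]
Keeping $f$ fixed, raise $\pi_0$ and $\pi_n$ to $\max\pi_i$. This changes each $E_{ik}$ by a bounded
factor.

We claim that $\sqrt{E_{ik}}\le\sqrt{E_{il}}+\sqrt{E_{lk}}$ if $\pi_l\le\min(\pi_i,\pi_k)$. For
$l\notin\xi$, insert $f(\xi+l)$ in the difference. For $\xi=\xi'+l$, insert $f(\xi'+i+k)$. Each term
of $E_{il}$ and of $E_{lk}$ then occurs once, with at most its own weight, which proves the claim.
Splitting repeatedly at an interior index with the largest $\pi_l$ gives
$\sqrt{E_{0n}}\le\sum\sqrt{E_{i,i+1}}$. Now use Cauchy--Schwarz and sum over the other spins.
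\end{proof}

If $W$ contains the $r$-neighborhood of $x$, we measure the failure of the Gibbs property at $x$ by
\[
\cG^W_x(\mu,\vt)=\sum_{\zeta:\,\zeta_x=0}
\Bigl(\cos\vt\sqrt{\mu_W(\zeta+x)}-\sin\vt\sqrt{v_x(\zeta)\mu_W(\zeta)}\Bigr)^2.
\]
This is convex in $\mu$, and its square root is Lipschitz in $\vt$. Let
$h_{A|\Lambda}(\mu,\vt)$ be the Hellinger distance between $\mu_{\Lambda\cup A}$ and
$\mu_\Lambda(\eta_\Lambda)\,\nu_\vt(\eta_{A\setminus\Lambda}|\eta_\Lambda)$.

\begin{lemma}\label{glau}
If $W$ contains $\Lambda$ and the $(n+r)$-neighborhood of $A$, then
\[
h_{A|\Lambda}(\mu,\vt)^2\lesssim\sum_{\dist(x,A)\le n}\cG_x^W(\mu,\vt)+|A|e^{-cn}.
\]
\end{lemma}

\begin{proof}
Let $U$ be the $n$-neighborhood of $A$ with $\Lambda$ removed. Given the configuration $\tau$ on
$W\setminus U$, let $f$ be the conditional density of $\mu$ with respect to $\nu=\nu^\tau_{\vt,U}$. Then
$h(f\nu,\nu)^2\le2\Var_\nu\sqrt f$, and the mean over $\tau$ of $\nu(\Var_x\sqrt f)$ is comparable to
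$\cG^W_x$. Apply \eqref{poi}. By \eqref{mix}, the restriction of $\nu$ to $A\setminus\Lambda$ is within
$C|A|e^{-cn}$ of $\nu_\vt(\cdot|\eta_\Lambda)$ in total variation. Now project onto $\Lambda\cup A$.
\end{proof}

The fugacity can be read off from a distant block by Widom's insertion formula \cite{Wi}.

\begin{lemma}\label{widom}
Let $V$ contain the $r$-neighborhood of $\supp K_B$, and let $W=V\setminus\supp K_B$. One can
couple $\eta\sim\mu$ with a random variable $Z$ and an angle $\hat\vt=\hat\vt(Z)$, with
$\sin2\hat\vt\gtrsim\ell^{-d/2}$, so that the conditional law $\mu^Z$ of $\eta$ obeys
\[
\bbE\,\cG_x^W(\mu^Z,\hat\vt)\lesssim\ell^{-d}\Bigl(1+\sum_{y\in\supp K_B}D^V_{xy}(\mu)\Bigr)
\]
for every $x$ whose $r$-neighborhood lies in $W$.
\end{lemma}

\begin{proof}
Write $K=K_B$, $N=N_B$ and $N^*=\sum K(y)(1-\eta_y)v_y$, so that $N+N^*\asymp\ell^d$. Put
$P(\eta)=(\sqrt{N+1},\sqrt{N^*+1})$. Let $\gamma\ge0$ be a Lipschitz function supported in $[0,1]^2$
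with $\int\gamma^2=1$. Give $(\eta,Z)$ the density $\psi^2$, where
$\psi(\eta,Z)=\sqrt{\mu(\eta)}\,\gamma(Z-P(\eta))$, and let $\tan\hat\vt=Z_1/Z_2$. Then $Z_i\ge1$ and
$Z_1^2+Z_2^2\asymp\ell^d$. Also $Z_1$ and $Z_2$ are within $2$ of $\sqrt N$ and $\sqrt{N^*}$.

Let $q(\zeta,Z)$ be the joint density of $(\eta_W,Z)$. Fix $\zeta$ with $\zeta_x=0$. Below, $\xi$ runs
over the extensions of $\zeta$ to $V$ with $\xi_y=0$. By the definitions of $N^*$ and $N$,
\begin{align*}
Z_2\sqrt{q(\zeta+x,Z)}&=\Bigl(\sum_{y,\xi}K(y)\,v_y\,\psi(\xi+x,Z)^2\Bigr)^{1/2}
+O\bigl(\sqrt{q(\zeta+x,Z)}\bigr),\\
Z_1\sqrt{v_x\,q(\zeta,Z)}&=\Bigl(\sum_{y,\xi}K(y)\,v_x\,\psi(\xi+y,Z)^2\Bigr)^{1/2}
+O\bigl(\sqrt{q(\zeta,Z)}\bigr).
\end{align*}
Subtract, use the triangle inequality in $\ell^2$, sum over $\zeta$ and integrate. This gives
\[
\ell^d\,\bbE\,\cG^W_x\lesssim1+\sum_yK(y)\sum_{\xi_x=\xi_y=0}
\int\bigl(\sqrt{v_y}\,\psi(\xi+x,Z)-\sqrt{v_x}\,\psi(\xi+y,Z)\bigr)^2dZ.
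\]
With $a^2=v_y\mu(\xi+x)$ and $a'^2=v_x\mu(\xi+y)$, the integral is at most a constant times
$(a-a')^2+\min(a,a')^2|P(\xi+x)-P(\xi+y)|^2$. The first term is handled by \eqref{far}. Since $N$ and
$N^*$ change by $O(1)$, the second is at most a constant times
\[
\frac{\mu(\xi+y)}{N(\xi+y)+1}+\frac{v_y\,\mu(\xi+x)}{N^*(\xi+x)+1}.
\]
Its sum against $K(y)$ is at most $\mu\bigl(\frac N{N+1}+\frac{N^*}{N^*+1}\bigr)\le2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PC}]
Take $B=5e_1$. By Lemmas~\ref{move} and \ref{widom},
$\bbE\,\cG_x^W(\mu^Z,\hat\vt)\lesssim\ell^{-d}+\ell^{-2}\lesssim\ell^{-1}$ for $|x|\le\ell$. Apply
Lemma~\ref{glau} with $n=\ell^{1/(2d)}$, $A=\{|x|\le n\}$ and $\Lambda=\emptyset$. It gives
$\bbE\,h(\mu^Z_A,\nu_{\hat\vt}|_A)^2\lesssim\ell^{-1/2}$. The required mixture is $\bbE\,\nu_{\hat\vt}$.
\end{proof}

We also record two elementary bounds. For $a\ge0$, $\bar a>0$ and
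$l=1+\log(1+|a-\bar a|/\bar a)$,
\begin{equation}\label{elem}
a\,|\log(a/\bar a)|\le|a-\bar a|\,l,\qquad
a^2\log(a^2/\bar a^2)-a^2+\bar a^2\lesssim(a-\bar a)^2\,l.
\end{equation}

\section{Local Equilibrium Estimates for the Conditioned Process}\label{s4}

Fix an admissible $E$, and write $\mu_t=\mu^E_t$ and $\vt=\vt_R$. The profile is now
deterministic. The conditioned process is a Doob transform. Let $\alpha_t(\eta)$ be the probability that
$\eta_t=\eta$ and that the constraints up to time $t$ hold. Let $\beta_t(\eta)$ be the probability of the
later constraints given $\eta_t=\eta$. Then $\mu_t=\alpha_t\beta_t/\bbP(E)$ is continuous in $t$. Between
the constraint times it is smooth, it is positive on all configurations with the right number of
particles, and
\begin{equation}\label{cont}
\frac d{dt}\mu_t(F)=\sum_{b,\eta}\phi_b(\eta)[F(\eta^b)-F(\eta)],\qquad
\phi_b(\eta)=\mu_t(\eta)c_b(\eta)\frac{\beta_t(\eta^b)}{\beta_t(\eta)}.
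\end{equation}
Put $k(\phi|m)=\phi\log(\phi/m)-\phi+m$ and $k_b=\sum_\eta k(\phi_b(\eta)|\mu_t(\eta)c_b(\eta))$.
Since $\partial_t\beta=-L\beta$, we have $\sum_bk_b=\frac d{dt}\mu_t(\log\beta_t)$. The function
$\mu_t(\log\beta_t)$ is continuous and runs from $\log\bbP(E)$ to $0$. Thus
\begin{equation}\label{cost}
\int\sum_bk_b\,dt\le R^{1/6}.
\end{equation}

Let $b=(x,y)$ with $y=x+e_i$, and let $W\supset A_b$. By a \emph{pair} we mean $(\eta,\eta^b)$, where
$\eta\in\{0,1\}^W$ has positive probability, $\eta_x=1$ and $\eta_y=0$. Let $m,m'$ be the values of
$c_b\mu_W$ on the pair, let $\phi,\phi'$ be those of the marginal of $\phi_b$, and let
\[
e=(\sqrt m-\sqrt{m'})^2+k(\phi|m)+k(\phi'|m').
\]
The function $k$ is convex and homogeneous, and
\begin{equation}\label{young}
(\sqrt\phi-\sqrt m)^2\le k(\phi|m),\qquad\phi u\le k(\phi|m)+m(\exp u-1).
\end{equation}
It follows that
\begin{equation}\label{pair}
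|\phi-\phi'|\lesssim\sqrt{me}+e,\qquad\sum_{\rm pairs}e\lesssim D_b^W+k_b.
\end{equation}
The mean current $j_b=\sum_{\rm pairs}(\phi-\phi')$ does not depend on $W$.

Fix $\frac12\le a<a'\le1$ with $a'-a\ge(\log R)^{-3}$. Let $V=\Lambda(a')$ and
\[
e_b=D_b^V(\mu_t)+k_b,\qquad\cE=\cE(a')=R^{1/6}+\int_{|t|<(a'R)^2}D(V;\mu_t)\,dt.
\]
First we check that the block densities stay near the profile between the times at which they are
recorded.

\begin{lemma}\label{time}
For $(x,t)\in Q(a)$,
\[
\mu_t\bigl((\Theta_{B(x)}-\vt(x,t))^2\bigr)\lesssim\veps_1(x,t):=
\ell^{-d}\Bigl(1+\int_{t-\ell^2}^t\sum_{\dist(b,x)\le3\ell}e_b\Bigr).
\]
\end{lemma}

\begin{proof}
Let $N=N_{B(x)}$, $N_0=|K|\rho(\vt(x,t))$ and $n_0=1+|K|\sin^22\vt(x,t)$. Put
\[
F=\sqrt{(N-N_0)^2+n_0^2}-n_0.
\]
By \eqref{angle}, $F\asymp\ell^d(\Theta_{B(x)}-\vt(x,t))^2$. At the time $t'$ of \eqref{prof},
$F\lesssim1$. For neighbors $y,y'$ we have $|K_B(y)-K_B(y')|^2\lesssim\ell^{-2}(K_B(y)+\ell^{-d})$. An
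exchange that changes $\eta$ involves both a particle and a hole, so
\[
\sum_b|N(\eta^b)-N(\eta)|^2\lesssim\ell^{-2}\bigl(1+\min(N,|K|-N)\bigr)
\lesssim\ell^{-2}(n_0+|N-N_0|).
\]
Also $|dF/dN|\le1$ and $|dF/dN|^2\lesssim F/(n_0+|N-N_0|)$. Hence
$\sum_b|F(\eta^b)-F(\eta)|^2\lesssim\ell^{-2}(1+F)$. By \eqref{cont}, \eqref{pair} and Cauchy--Schwarz,
the time derivative of the mean of $F$ is at most
$C\ell^{-2}(1+\mu(F))+C\sum_{\dist(b,x)\le3\ell}e_b$. Apply Gronwall's inequality on $[t',t]$.
\end{proof}

\begin{proposition}\label{LE}
There is a function $\veps\ge\ell^{-d}$ on $Q(a)$ with
\begin{equation}\label{eps}
\int\sum_{x}\veps(x,t)\,dt\le R^{\kappa/4}\ell^2\,\cE
\end{equation}
and the following property. If $A$ lies within distance $r+1$ of $x$, and $\Lambda\subset\Lambda(a)$
lies in one of the half-spaces $\{y:\pm(y_i-x_i)\le r+1\}$, then
\begin{equation}\label{key}
h_{A|\Lambda}(\mu_t,\vt(x,t))^2\le\veps(x,t).
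\end{equation}
If $E$ also determines $\vt_{\delta R}$, then $(\vt_{\delta R}-\vt)^2\le C_\delta\,\veps$ on $Q(\delta)$.
\end{proposition}

\begin{proof}
Let $n=(\log R)^2$ and $\veps_0(x)=\ell^{-d}(1+\sum_{|y-x|\le10\ell}D^V_{xy})$. Define
\[
\veps=C(\log R)^{4d+1}\Bigl(\sum_{|x'-x|\le 2n}\veps_0(x')
+\ell^{-d}\sum_{|x'-x|\le3\ell}\veps_0(x')+\veps_1\Bigr).
\]
By Lemma~\ref{move}, the sum of $\veps_0$ over the sites involved is at most
$C(R/\ell)^d+C\ell^2D(V;\mu_t)$. Since $R^2(R/\ell)^d\le\ell^2R^{1/8}$, this and \eqref{cost} give
\eqref{eps}.

Apply Lemma~\ref{widom} with $B=B(x)\pm5e_i$, so that $\Lambda\subset W$. It gives
$\bbE\,\cG^W_{x'}(\mu^Z,\hat\vt)\lesssim\veps_0(x')$ for $|x'-x|\le\frac52\ell$. Let
$U=\supp K_{B(x)}$. Expand $S_U(\mu^Z|\nu_{\hat\vt})$ by the chain rule, one site at a time. By
\eqref{elem}, each term is at most $C\log R$ times the corresponding squared Hellinger distance, which
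Lemma~\ref{glau} bounds. So
\[
\bbE\,S_U(\mu^Z|\nu_{\hat\vt})\lesssim(\log R)^{2d+1}\sum_{|x'-x|\le3\ell}\veps_0(x').
\]
By \eqref{lap}, Bernstein's inequality holds for $N_{B(x)}$ under $\nu_{\hat\vt}$. With \eqref{angle} it
says that $\nu_{\hat\vt}(\exp[c\ell^d(\Theta_{B(x)}-\hat\vt)^2])\lesssim1$. The entropy inequality and
Lemma~\ref{time} now give
\begin{equation}\label{hat}
\bbE(\hat\vt-\vt(x,t))^2\lesssim(\log R)^{2d+1}\ell^{-d}\sum_{|x'-x|\le3\ell}\veps_0(x')+\veps_1.
\end{equation}
By convexity and the Lipschitz property of $\sqrt\cG$,
\[
\cG^W_{x'}(\mu_t,\vt(x,t))\lesssim\veps_0(x')+\bbE(\hat\vt-\vt(x,t))^2 .
\]
A second use of Lemma~\ref{glau} proves \eqref{key}. Finally, the proof of \eqref{hat} applies, with the
same $\hat\vt$ and a constant depending on $\delta$, to the smaller blocks that define $\vt_{\delta R}$.
This gives the last assertion.
\end{proof}

We draw two consequences. Functions of $x$ are evaluated on a bond at its first endpoint. Taking
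$\Lambda=\emptyset$ in \eqref{key} shows that $\sum_{\rm pairs}m\lesssim\sin^22\vt+\veps$. So by
\eqref{pair}, for $A_b\subset W\subset V$,
\begin{equation}\label{cur}
|j_b|\le\sum_{\rm pairs}|\phi-\phi'|\lesssim
(\sin2\vt+\sqrt\veps)\sqrt{D^W_b+k_b}+D^W_b+k_b.
\end{equation}
Next let $|x-y|\ge(\log R)^2$. Use \eqref{key} twice, and then \eqref{mix}. On the union of the
$r$-neighborhoods of $x$ and $y$, the measure $\mu_t$ is within Hellinger distance
$C\sqrt{\veps(x)+\veps(y)}$ of the product of the restrictions of $\nu_{\vt(x)}$ and $\nu_{\vt(y)}$. For
this product, \eqref{far} is comparable to
\[
(\tan\vt(x)-\tan\vt(y))^2\cos^2\vt(x)\cos^2\vt(y)=\sin^2(\vt(x)-\vt(y)).
\]
Since $\sqrt{D_{xy}}$ is Lipschitz in the Hellinger distance, for any $W$ containing the two
neighborhoods,
\begin{equation}\label{grad}
(\vt(x,t)-\vt(y,t))^2\lesssim D^W_{xy}(\mu_t)+\veps(x,t)+\veps(y,t).
\end{equation}

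\section{Caccioppoli Estimates on the Entropy}\label{s5}

We compare $\mu_t$ with $\bar\nu=\nu_{\bar\lambda}$, where $\bar\lambda=\lambda(\bar\vt)$ and $\bar\vt$ is
a time independent function on the torus with
\begin{equation}\label{test}
M_0^{-1}s\le\sin2\bar\vt\le M_0s,\qquad|\nabla_b\bar\vt|\le M_0\,\sigma/R.
\end{equation}
Here $\nabla_b$ is the difference along $b$. Constants $C_0$, and the meaning of large $R$, may depend on
$M_0$. Put
\[
\Pi=|\vt-\bar\vt|^2+\sigma^{2-p}|\vt-\bar\vt|^p+\sigma^2R^{-2}.
\]

\begin{proposition}\label{cacc}
Let $Q\subset Q'\subset Q(a)$ be concentric translates of $Q(a_1)$ and $Q(a_1+\gamma)$, with
$\gamma\ge(\log R)^{-3}$. Write $Q=\Lambda\times(t_-,t_+)$, and let $\cX$ and $e(Q')$ be the integrals over
$Q'$ of $\Pi$ and of $e_b$, with counting measure in space. There is a weight $0\le w\le1$, supported in
$Q'$ and depending only on the cylinders, such that for $t_-\le t_1\le t_+$,
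\begin{multline}\label{cac}
S_\Lambda(\mu_{t_1}|\bar\nu)+c\int_{t_-}^{t_1}D(\Lambda;\mu_t)\,dt
\le-\int^{t_1}\sum_bw_b\,j_b\,\nabla_b\bar\lambda\,dt\\
+\frac{C_0}{\gamma R}\sqrt{\cX\,e(Q')}+\frac{C_0}{(\gamma R)^2}\,\cX+R^{-\kappa/2}\cE+2R^{1/6}.
\end{multline}
The constant $c>0$ does not depend on $M_0$.
\end{proposition}

\begin{proof}
Let $\Lambda_n$ be the $n$-neighborhood of $\Lambda$, for integers $0\le n\le\gamma R/2$. Let $g$ be the
density of $\mu_t$ with respect to $\bar\nu$ on $\Lambda_n$. The derivative of $S_{\Lambda_n}$ is given by
\eqref{cont} with $F=\log g$. Only bonds that meet $\Lambda_n$ contribute. For such a bond, use pairs in
$W=\Lambda_n\cup A_b$, and let $A=A_b\setminus\Lambda_n$. Put
\[
\omega=\log\frac{\nu_\vt(\eta_A|\eta_{\Lambda_n})}{\mu_t(\eta_A|\eta_{\Lambda_n})},\qquad
\chi=\log\frac{\bar\nu(\eta_A|\eta_{\Lambda_n})}{\nu_\vt(\eta_A|\eta_{\Lambda_n})},
\]
where $\vt$ is the value of the profile at $b$. Primes denote values at $\eta^b$. By \eqref{db}, the bond
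contributes exactly
\begin{equation}\label{bond}
-j_b\nabla_b\bar\lambda+\sum_{\rm pairs}(\phi-\phi')\Bigl[\log\frac{m'}m+\omega'-\omega\Bigr]
+\sum_{\rm pairs}(\phi-\phi')(\chi'-\chi).
\end{equation}

\emph{Interior bonds.} If $A$ is empty, then $\omega=\chi=0$. By \eqref{young} with
$u=\pm\frac12\log(m'/m)$,
\[
(\phi-\phi')\log(m'/m)\le2k(\phi|m)+2k(\phi'|m')-2(\sqrt m-\sqrt{m'})^2.
\]
Apart from the first term of \eqref{bond}, these bonds therefore give at most
$2\sum k_b-cD(\Lambda;\mu_t)$.

\emph{Boundary bonds.} If $A$ is not empty, then \eqref{key} applies with $\Lambda_n$ in place of
$\Lambda$. So $y=m(\exp(\omega/2)-1)^2+m'(\exp(\omega'/2)-1)^2$ obeys $\sum_{\rm pairs}y\lesssim\veps$. Also
$\omega,\omega'\ge-C\log R$. We claim that
\begin{equation}\label{bdry}
(\phi-\phi')\bigl[\log(m'/m)+\omega'-\omega\bigr]\lesssim(e+\sqrt{ey})\log R.
\end{equation}
By symmetry we may suppose $\phi\ge\phi'$. Write the bracket as
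\[
\log\frac{m'\exp\omega'}{m+e}+\log\frac{m+e}m-\omega,
\]
and recall that $\phi-\phi'\lesssim\sqrt{e(m+e)}$. The first term is at most
$2(\sqrt e+\sqrt y)/\sqrt{m+e}$. The third is at most $C\min(1,\sqrt{y/m})\log R$. If $e\le m$, the second
is at most $e/m$. If $e>m$, use $\phi\log((m+e)/m)\le2e$, which follows from \eqref{young}. This proves
\eqref{bdry}.

Next, $|\nabla_b\bar\lambda|\le C_0\sigma/(sR)$. So \eqref{field} gives
\[
|\chi|\lesssim|\lambda(\vt)-\lambda(\bar\vt)|+C_0\sigma/(sR)\le C_0\log R.
\]
Apply the first bound in \eqref{elem} to the sines and to the cosines. It gives
$|\chi|\sin2\vt\le C_0\sqrt\Pi$. By \eqref{cur} and \eqref{bdry}, the two sums in \eqref{bond} are together at
most
\begin{equation}\label{flux}
C_0\sqrt{\Pi\,e_b}+C_0\,(e_b+\sqrt{\veps e_b})\log R.
\end{equation}

\emph{The entropy.} We claim that
\begin{equation}\label{ent}
S_{\Lambda_n}(\mu_t|\bar\nu)\le C_0\sum_{x\in\Lambda_n}(\Pi+R^{\kappa/2}\veps).
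\end{equation}
Use the chain rule in lexicographic order. Let $\Delta$ be the Hellinger distance between the laws of
$\eta_x$, given the earlier spins, under $\mu_t$ and $\bar\nu$. By \eqref{elem} and \eqref{test}, their
relative entropy is at most $C_0(\Delta^2+\sigma^{2-p}\Delta^p)$. By \eqref{field}, the conditional law
under $\nu_\vt$ is a Lipschitz function of $\vt$ in the Hellinger distance, and the one under
$\nu_{\bar\vt(x)}$ is within $C_0\sigma/R$ of the one under $\bar\nu$. So
$\Delta\le\Delta_1+C_0(|\vt-\bar\vt|+\sigma/R)$, where $\Delta_1\le2$ and $\mu_t(\Delta_1^2)\le\veps$ by
\eqref{key}. With \eqref{sig}, this proves \eqref{ent}.

Finally, let $\zeta(t)$ rise linearly from $0$ at the bottom of $Q'$ to $1$ at $t_-$, and equal $1$
afterwards. Then $\zeta'\le(\gamma R)^{-2}$. Integrate $\frac d{dt}(\zeta S_{\Lambda_n})$ up to $t_1$,
average over $n$, and use $S_{\Lambda_n}\ge S_\Lambda$. The weight $w_b$ is $\zeta$ times the fraction of $n$
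for which $b$ meets $\Lambda_n$. Each bond is a boundary bond for $O(1)$ values of $n$, so \eqref{flux}
acquires a factor $C/(\gamma R)$. By \eqref{eps} and Cauchy--Schwarz, the terms of \eqref{flux} and
\eqref{ent} that do not contain $\Pi$ contribute at most
\[
C_0\Bigl(\frac{R^{\kappa/8}\ell\log R}{\gamma R}+\frac{R^{3\kappa/4}\ell^2}{(\gamma R)^2}\Bigr)\cE
\le R^{-\kappa/2}\cE.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PA}]
Take $\bar\vt=\vt_*$. The term with the current vanishes, and $\cX\lesssim\sigma^2R^{d+2}$. With centered
cylinders, $a=a_1+\gamma$ and $a'=a_1+2\gamma$, \eqref{cac} gives
\[
\cE(a_1)\le\tfrac12\cE(a_1+2\gamma)+C\gamma^{-2}\sigma^2R^d.
\]
Start at $a_1=\frac78$ and iterate $C\log R$ times, with $\gamma=1/(40i^2)$ at step $i$. The radii stay below
$1$, and $\cE(1)\lesssim R^{d+2}$. Hence $\cE(\frac78)\lesssim\sigma^2R^d$. One more use of \eqref{cac}, with
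$Q=Q(\frac23)$ and $Q'=Q(\frac34)$, bounds the entropy.
\end{proof}

The entropy in turn controls the profile. If $t\in\ell^2\bbZ$ and $\Lambda$ is a cube, then
\begin{equation}\label{back}
\sum_{\dist(x,\Lambda^c)>3\ell}(\vt(x,t)-\vt_*)^2\lesssim S_\Lambda(\mu_t|\nu_{\vt_*})+R^{1/8}.
\end{equation}
Indeed, at such a time $N_B=|K|(\rho(\vt_*)+\Delta_B)+O(1)$ almost surely, where $\Delta_B$ is the value of
$\rho(\vt)-\rho(\vt_*)$ on $\{x:B(x)=B\}$. Apply the entropy inequality and \eqref{lap} to $\sum t_BN_B$,
with $t_B=c\Delta_B/(|\Delta_B|+s^2)$ and $c$ small. Then use \eqref{angle}.

\section{Decay of the Oscillation}\label{s6}

We will use the De Giorgi--Nash--Moser theorem \cite{Na,Mo,AS} in the following form. Write
$Q_a=(-a,a)^d\times(-a^2,a^2)$. Let $u$ be locally in $L^\infty_tL^2_x\cap L^2_tH^1_x$ and solve
\begin{equation}\label{pde}
\partial_tu=\nabla\cdot(\mathbf a(x,t)\nabla u)
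\end{equation}
weakly in $Q_{1/2}$. Here $\mathbf a$ is measurable, bounded and uniformly positive, but not necessarily
symmetric. Then the H\"older norm of $u$ on $Q_{1/4}$ is at most $C\|u\|_{L^1(Q_{1/2})}$. The exponent and $C$
depend only on $d$ and the bounds on $\mathbf a$.

Suppose that Proposition~\ref{PB} fails for a given $\delta$. Then there is a sequence $R\to\infty$ of
systems and admissible events with $X(\delta R)>\sigma/2$. We show that this is impossible if $\delta$ is
small. Take $a=\frac34$ and $a'=\frac78$ in Sections~\ref{s4} and \ref{s5}, so that
$\cE\lesssim\sigma^2R^d$. We pass to subsequences freely. Constants do not depend on $\delta$ unless we say
so.

\medskip\noindent{\it Step 1: Rescaling.} Let
\[
z_R(x,t)=\sigma^{-1}\bigl(\vt(\lfloor Rx\rfloor,R^2t)-\vt_*\bigr).
\]
It is bounded in $L^p(Q_1)$ and takes values in $I_R=\{z:0\le\vt_*+\sigma z\le\pi/2\}$. On $I_R$ put
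\[
M_R(z)=\frac{\sin2(\vt_*+\sigma z)}s,\qquad
\Phi_R(z)=\frac{\rho(\vt_*+\sigma z)-\rho(\vt_*)}{\sigma s}.
\]
The function $M_R$ is concave and $4$-Lipschitz. It vanishes at the ends of $I_R$, and $M_R(0)=1$. Also
$\Phi_R'\asymp M_R$. So we may assume that $I_R\to I$, and that $M_R\to M$ and $\Phi_R\to\Phi$ locally
uniformly. Either $I$ is bounded, or $\sigma\to0$ and $M$ is affine. By concavity,
\begin{equation}\label{Phi}
M(z')\,|z-z'|\lesssim|\Phi(z)-\Phi(z')|\lesssim(1+|z|+|z'|)\,|z-z'|,
\end{equation}
and the same holds for $M_R,\Phi_R$. By \eqref{eps}, the rescaled function $\veps/\sigma^2$ is
$O(R^{-7\kappa/4})$ in $L^1$. We may also assume that the measures $e_b\,dt/(\sigma^2R^d)$, moved to the
rescaled variables, converge weakly to a finite measure $\bar e$.

\medskip\noindent{\it Step 2: Compactness.} By \eqref{grad} and Lemma~\ref{move}, for lattice vectors $y$
with $(\log R)^2\le|y|\le R/20$,
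\begin{equation}\label{shift}
\int_{Q_{0.6}}|z_R(x+y/R,t)-z_R(x,t)|^2\lesssim|y|^2R^{-2}+R^{-7\kappa/4}.
\end{equation}
A shorter shift is the difference of two such shifts of length $O((\log R)^2)$. Let $\tilde z_R$ be the
moving average of $z_R$ over cubes of side $\lfloor R^{1-\kappa/2}\rfloor/R$. Then
$\|\nabla\tilde z_R\|_2\lesssim1$ and $\|\tilde z_R-z_R\|^2_2\lesssim R^{-\kappa}$ on $Q_{1/2}$. Since
$|z_R|\lesssim1/\sigma$, \eqref{sig} shows that $\tilde z_R-z_R\to0$ in $L^p$. By \eqref{back} and
Proposition~\ref{PA}, $\tilde z_R$ is bounded in $L^\infty_tL^2_x$. The parabolic Sobolev inequality
\begin{equation}\label{sob}
\iint|f|^{2+4/d}\lesssim\Bigl(\sup_t\int f^2\Bigr)^{2/d}\iint(|\nabla f|^2+f^2)
\end{equation}
then shows that $|z_R|^p$ is uniformly integrable on $Q_{1/2}$.

Let $u_R$ be the rescaling of $(\mu_t(\eta_x)-\rho(\vt_*))/(\sigma s)$. By \eqref{cont}, it satisfies a
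discrete continuity equation with current $Rj_b/(\sigma s)$. By \eqref{key} with $\Lambda=\emptyset$,
$u_R-\Phi_R(z_R)\to0$ in $L^1$. By \eqref{cur} with $W=A_b$, the current equals $M_R(z_R)Y_R$ plus a term
that tends to zero in $L^1$, where
\begin{equation}\label{Y}
|Y_R|^2\lesssim R^2\sigma^{-2}\bigl(D_b^{A_b}+k_b\bigr).
\end{equation}
In particular, $Y_R$ is bounded in $L^2$. Now $u_R$ is asymptotic in $L^1$ to $\Phi_R(\tilde z_R)$, which is
bounded in $L^1_tW^{1,1}_x$. Each fixed spatial mollification of $u_R$ has a time derivative bounded in
$L^1$. So $u_R$ is precompact in $L^1_{\rm loc}$. Since $\Phi$ is strictly increasing and
$|\Phi_R(z)|\gtrsim|z|$, we may assume that $z_R\to z$ almost everywhere, and hence in $L^p(Q_{1/2})$. We may
also assume that $Y_R\to Y$ weakly in $L^2$. Thus $z\in L^\infty_tL^2_x\cap L^2_tH^1_x$, and
\begin{equation}\label{lim}
\partial_tu+\nabla\cdot J=0,\qquad u=\Phi(z),\qquad J=M(z)Y.
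\end{equation}

\medskip\noindent{\it Step 3: The limit of \eqref{cac}.} From now on $a$ denotes a small radius. Let
$Q\subset Q'$ be concentric translates of $Q_a$ and $Q_{2a}$ inside $Q_{1/2}$. Let $\bar z(x)$ be affine,
with values in a compact subset of the interior of $I$ on $Q'$. Extend $\bar\vt=\vt_*+\sigma\bar z(\cdot/R)$
to the torus without increasing its range or its Lipschitz constant. Then \eqref{test} holds. The constant
$M_0$ is controlled by $|\nabla\bar z|$ and by upper and lower bounds for $M(\bar z)$.

Divide \eqref{cac} by $\sigma^2R^d$, take $t_1=t_+$, and let $R\to\infty$. The last two terms vanish. On
compact subsets of $Q$, the proof of \eqref{shift} and the bound \eqref{Y} involve only $D(\Lambda;\mu_t)$ and
errors that vanish. By weak lower semicontinuity,
\begin{equation}\label{L1}
c\int_Q(|\nabla z|^2+|Y|^2)\le-4\int_{Q'}w\,\frac{J\cdot\nabla\bar z}{M(\bar z)}+\mathcal R.
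\end{equation}
Here $0\le w\le1$, the constant $c$ does not depend on $\bar z$, and
\[
\mathcal R=\frac{C_0}a\sqrt{\cX\,\bar e(\overline{Q'})}+\frac{C_0}{a^2}\,\cX,\qquad
\cX=\int_{Q'}(|z-\bar z|^2+|z-\bar z|^p).
\]
For $\bar z=0$, the entropy term in \eqref{cac} and the bound \eqref{back} give in addition
\begin{equation}\label{L2}
\operatorname*{ess\,sup}_t\int_{\{x:(x,t)\in Q\}}z^2\,dx\lesssim\mathcal R.
\end{equation}

\medskip\noindent{\it Step 4: The current runs down the gradient.} We claim that
\begin{equation}\label{ell}
|\nabla z|^2+|Y|^2\le-C\,Y\cdot\nabla z\qquad\text{a.e.\ on }\{M(z)>0\}.
\end{equation}
Almost every point is a Lebesgue point, along parabolic cylinders, of $z$ in $L^p$, of $\nabla z$ and $Y$ in
$L^2$, and of $u$ and $J$ in $L^1$. At almost every point, the cylinders of radius $a$ also have
$\bar e$-measure $O(a^{d+2})$. Move such a point to the origin. Let $z_0,\xi,Y_0$ be the values of
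$z,\nabla z,Y$ there, and suppose $M(z_0)>0$. In this step the symbols $O$ and $o$ refer to $a\to0$ and may
depend on the point.

Write $\langle\cdot\rangle$ for the mean over $(-2a,2a)^d$, and let $|t|<4a^2$. By \eqref{L2} on the doubled
cylinders, $\langle z^2\rangle=O(1)$ uniformly in $t$. Let $0\le\zeta\le1$ be a cutoff in this cube, equal
to $1$ on three quarters of its volume, with $|\nabla\zeta|\lesssim1/a$. By \eqref{lim} and the Lebesgue
property of $J$, the oscillation of $\langle\zeta u\rangle$ in $t$ is $o(a)$. So we can choose constants
$z_a\to z_0$ such that $\bar z=z_a+\xi\cdot x$ obeys
\begin{equation}\label{mean}
\bigl\langle\zeta\,(\Phi(z)-\Phi(\bar z))\bigr\rangle=o(a)\qquad\text{uniformly in }t.
\end{equation}
Let $y=z-\bar z$, let $y_*(t)$ be a median of $y(\cdot,t)$, and let
$g(t)^2=a^2\langle|\nabla y|^2\rangle$. The time average of $g^2$ is $o(a^2)$, and
$\langle(y-y_*)^2\rangle\lesssim g^2$ by Poincar\'e's inequality.

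Suppose $y_*>0$. By \eqref{Phi}, the positive part of the integrand in \eqref{mean} contributes at least a
constant times $y_*$. The negative part contributes $O(g+g^2)$, because $|y|\le|y-y_*|$ where $y<0$. The
case $y_*<0$ is the same. Since also $y_*=O(1)$, we obtain $|y_*|\le O(g)+o(a)$. Hence $y^2$ has mean
$o(a^2)$ over $Q_{2a}$. By the rescaled form of \eqref{sob}, so does $|y|^{2+4/d}$, and therefore so does
$|y|^p$.

Thus $\cX=o(a^{d+4})$ and $\mathcal R=o(a^{d+2})$. Divide \eqref{L1} by $a^{d+2}$ and let $a\to0$. Since
$0\le a^{-d-2}\int w\le C$, we get $|\xi|^2+|Y_0|^2\le-CY_0\cdot\xi$, with $C$ independent of the point. This
is \eqref{ell}.

We have $\nabla u=\Phi'(z)\nabla z$ with $\Phi'\asymp M$. On $\{M(z)=0\}$, both $J$ and $\nabla u$ vanish
almost everywhere. So $|\nabla u|^2+|J|^2\le-CJ\cdot\nabla u$ almost everywhere. Where $\nabla u\ne0$, let
$\mathbf n$ be its direction and write $-J=|\nabla u|(\alpha\mathbf n+\mathbf v)$ with
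$\mathbf v\perp\mathbf n$, using the Euclidean norm. Put
$\mathbf a=\alpha\,\mathrm{Id}+\mathbf v\otimes\mathbf n-\mathbf n\otimes\mathbf v$ there, and
$\mathbf a=\mathrm{Id}$ elsewhere. Then $J=-\mathbf a\nabla u$. So $u$ solves \eqref{pde} in the sense of
distributions, with universal bounds on $\mathbf a$.

\medskip\noindent{\it Step 5: The energy class.} If $M$ is bounded, $u$ already lies in
$L^\infty_tL^2_x\cap L^2_tH^1_x$. Otherwise $M$ is affine and $I$ is a half-line, with endpoint $z_1$ say.
This happens when the density tends to $0$ or $1$. The function
$U=1+|u-\Phi(z_1)|\asymp1+M(z)^2$ then solves \eqref{pde}. It obeys $|\nabla U|^2/U\in L^1$, and
$U\in L^\gamma$ for some $\gamma>1$.

Define $F_n$ on $[1,\infty)$ by $F_n(1)=F_n'(1)=0$ and $F_n''(U)=U^{-1}\min(U,n)^{\gamma-1}$. Then
\[
\partial_tF_n(U)=\nabla\cdot\bigl(F_n'(U)\,\mathbf a\nabla U\bigr)-F_n''(U)\,\nabla U\cdot\mathbf a\nabla U.
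\]
To justify this, mollify the equation. For any vector field $\mathbf f$, the mollifications obey
$|\mathbf f^\veps|^2/U^\veps\le(|\mathbf f|^2/U)^\veps$, which makes every term uniformly integrable. Now
$F_n+(F'_n)^2/F_n''\le C_\gamma U^\gamma$, uniformly in $n$. Testing with the square of a cutoff and letting
$n\to\infty$ shows that $U^{\gamma/2}$ is locally in $L^\infty_tL^2_x\cap L^2_tH^1_x$. By \eqref{sob},
$U\in L_{\rm loc}^{\gamma(1+2/d)}$. After finitely many repetitions we may take $\gamma=2$, which is what we
need.

\medskip\noindent{\it Step 6: Conclusion.} By \eqref{Phi}, $\|u\|_{L^1(Q_{1/2})}\lesssim1$. So $u$ has a
universally bounded H\"older norm on $Q_{1/4}$. By \eqref{Phi} again, $|z|\lesssim1$ there. Let $z'<z''$ be
two points of $I$ in this bounded range. Concavity and $M(0)=1$ give
$M(y)\gtrsim\min(y-z',z''-y)$ between them, so $(z''-z')^2\lesssim\Phi(z'')-\Phi(z')$. Hence $z$ too has a
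universal H\"older modulus on $Q_{1/4}$. There is therefore a universal $\delta$ for which the oscillation of
$z$ on $Q_\delta$ is at most $\frac14$.

For this $\delta$, the last assertion of Proposition~\ref{LE} and \eqref{sig} show that the rescaling of
$(\vt_{\delta R}-\vt)/\sigma$ tends to zero in $L^p(Q_\delta)$. Since $z_R\to z$ in $L^p$, we find
$\limsup X(\delta R)/\sigma\le\frac14$. This contradicts $X(\delta R)>\sigma/2$. Proposition~\ref{PB} is
proved, and with it Theorems~\ref{T1} and \ref{T2}.\qed

\end{document}
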